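# Lossless critical Strichartz estimates on flat tori up to time $N^{-\varepsilon}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that on every flat torus, in every dimension, the critical Strichartz estimate at frequency $N$ holds without loss on time intervals of length $N^{-\varepsilon}$, for every $\varepsilon>0$. For $0<\varepsilon<2$ the best constant converges to the Euclidean one. In dimensions $d\ge3$, the longest intervals previously known had length $N^{-\frac{d+1}{d+2}-\varepsilon}$.

## 1. Introduction

Let $d\ge1$ and $p=2(d+2)/d$. Throughout, $M=\mathbb R^d/\Lambda$ is a flat torus with Lebesgue measure, and every nonzero vector of $\Lambda$ has length at least $1$. Every flat torus has this form after a dilation. For $N\geq 1$, let $\mathcal H_N$ be the span of the characters $e^{ik\cdot x}$ of $M$ with $|k|\le N$. Let $C_M(N,T)$ be the best constant in
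$$\|e^{it\Delta}f\|_{L^p([0,T]\times M)}\le C_M(N,T)\|f\|_{L^2(M)},\qquad f\in\mathcal H_N,$$
and put $\mathbf C(N,T)=\sup_M C_M(N,T)$. Let $S_d$ be the best constant in Strichartz's inequality $\|e^{it\Delta}g\|_{L^p(\mathbb R^{1+d})}\le S_d\|g\|_{L^2(\mathbb R^d)}$.

### Previous results

Bourgain and Demeter [BD], extending [Bo], proved $C_M(N,1)\lesssim_\varepsilon N^\varepsilon$. Lossless bounds $C_M(N,T)=O(1)$ are known in the following cases.

| Torus | Length $T$ | Source |
|---|---|---|
| any (indeed any compact manifold) | $N^{-1}$ | Burq–Gérard–Tzvetkov [BGT] |
| rectangular, any $d$ | $N^{-\frac{d+1}{d+2}-\varepsilon}$ | Quinn [Q, Theorem 1.1] |
| square, $d=2$ | $(\log N)^{-1}$ | Herr–Kwak [HK1] |
| $d=1$ | $(\log N)^{-C}$ | Skouloudis–Yu [SY] |

Liang, Shen and Wang [LSW] treat other rational dispersion relations for $d=2$. On unit intervals, the sharp loss $(\log N)^{1/6}$ for $d=1$ is proved in [DFGGL] and [LY]. Wang and Xiong [WX] obtain a loss $(\log N)^{1/2}$ on irrational rectangular tori with $d=2$.

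To my knowledge, Quinn's is the best lossless estimate for $d\ge3$ and for general irrational tori with $d=2$. Quinn proposes $T=N^{-\varepsilon}$ as a goal, and also raises the extension to all flat tori. We prove both, with the sharp constant.

**Theorem.** *For every $d\ge1$ and $\varepsilon>0$,*
$$\limsup_{N\to\infty}\mathbf C(N,N^{-\varepsilon})\le S_d .$$
*In particular, for every $M$, every $N\ge1$ and every $f\in\mathcal H_N$,*
$$\|e^{it\Delta}f\|_{L^p([0,N^{-\varepsilon}]\times M)}\le C_{d,\varepsilon}\|f\|_{L^2(M)}.\tag{1}$$
*If $\varepsilon<2$, then $C_M(N,N^{-\varepsilon})\to S_d$ for every $M$.*

### What is new

Estimate (1) is new for all $d\ge3$, even on the square torus, and for irrational tori with $d=2$. For $d=3$ it replaces $N^{-4/5-\varepsilon}$ by $N^{-\varepsilon}$. On the circle and the square two-dimensional torus, the intervals of [SY] and [HK1] are longer than ours.

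The range $\varepsilon>0$ is optimal. On the square torus, the usual major arc computation for Bourgain's example $\sum_{k\in[1,N]^d}e^{ik\cdot x}$ gives $C_M(N,1)^p\gtrsim\log N$.

A diagonal argument gives $\varepsilon(N)\to0$ with $\mathbf C(N,N^{-\varepsilon(N)})\to S_d$. Interpolating (1) with conservation of mass gives lossless $L^q_tL^r_x$ estimates on $[0,N^{-\varepsilon}]$ for all admissible pairs with $r\le p$. We do not treat $r>p$, which includes the $L^2_t$ endpoint of [Q, Theorem 1.2].

### Method

The only deep input is the refined decoupling theorem of Guth–Iosevich–Ou–Wang, found independently by Du–Zhang. It implies that the $L^p$ norm over an interval of length $\rho^2$ comes from times at which mass concentrates in a $\rho$-ball.

Our main observation is that concentration at two times $s$ apart forces a gap in the spectrum: a substantial part of $f$ has no frequency differences between about $\rho/s$ and $1/s$. Conversely, a gap forces the concentration times to be well distributed, and this enlarges the gap. After boundedly many steps the gap extends past $2N$, so substantial mass lies in one small frequency cube.

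It follows that, apart from a few small cubes, the solution is significant only on a few much shorter time intervals. A finite induction on $T$ then gives the theorem. Inverse results of a related kind were proved by different methods in [HK2] and [SY].

## 2. Notation

Write $U(t)=e^{it\Delta}$, $\|f\|=\|f\|_{L^2}$, and $\|Uf\|_E=\|Uf\|_{L^p(E\times M)}$ for $E\subset\mathbb R$. Put $\theta=1/(d+2)$, so that $\theta p=2/d$. All implicit constants, $o(1)$ terms and largeness conditions on $N$ are independent of $M$, the data and the time intervals.

Let $v$ be the volume of $M$ and let $\Gamma=\{k:k\cdot\Lambda\subset2\pi\mathbb Z\}$. For $k\in\Gamma$ put $e_k=v^{-1/2}e^{ik\cdot x}$ and $\hat f(k)=\langle f,e_k\rangle$. The *spectrum* of $f$ is the support of $\hat f$, and $P_\Omega$ is the projection to frequencies in $\Omega$. For $\xi\in\Gamma$ we have the Galilean identity
$$|U(t)(e^{i\xi\cdot x}f)|(x)=|U(t)f|(x-2t\xi).\tag{2}$$

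By the transference theorem [Ba], every point of $\mathbb R^d$ is within $\pi d$ of $\Gamma$. Comparing volumes of Voronoi cells gives
$$\#(\Gamma\cap A)\le v\,|A+B(0,\pi d)|.\tag{3}$$
In particular, a set of diameter $L\ge1$ contains $O(vL^d)$ points of $\Gamma$. If the spectrum of $f$ lies in $K$ such sets, then $\|Uf\|_\infty\lesssim(KL^d)^{1/2}\|f\|$.

Let $|x|_M=\operatorname{dist}(x,\Lambda)$. For Schwartz $G$ and $0<r\le1$, Poisson summation and the $1$-separation of $\Lambda$ give
$$\frac{r^d}{v}\sum_{\xi\in\Gamma}\hat G(r\xi)e^{i\xi\cdot x}=\sum_{\lambda\in\Lambda}G\Big(\frac{x-\lambda}{r}\Big)=O_A\big((1+|x|_M/r)^{-A}\big).\tag{4}$$
If $Z\subset M$ is $r$-separated, then
$$\sum_{z\in Z}(1+|x-z|_M/r)^{-2d}\lesssim1.\tag{5}$$

Fix a Schwartz function $\chi\ge0$ such that $\chi\ge1$ on the unit ball and $\hat\chi$ is supported in the unit ball. Define
$$\chi_{y,r}(x)=\sum_{\lambda\in\Lambda}\chi\Big(\frac{x-y-\lambda}{r}\Big),\qquad m_f(t,r)=\max_{y\in M}\int_M\chi_{y,r}\,|U(t)f|^2 .$$

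## 3. Refined decoupling and mass concentration

Fix a real $\varphi\in C_c^\infty((-1,1)^d)$ with $\sum_{j\in\mathbb Z^d}\varphi(\cdot-j)^2=1$. For $R\ge1$ and $w=(y,\xi)\in R^{1/2}\mathbb Z^d\times R^{-1/2}\mathbb Z^d$, put
$$\hat\phi_w(\zeta)=R^{d/4}e^{-iy\cdot\zeta}\varphi(R^{1/2}(\zeta-\xi)).$$
These functions form a Parseval frame of $L^2(\mathbb R^d)$. We only use those with $|\xi|\le1+\sqrt d$. For $0\le t\le R$,
$$|e^{it\Delta}\phi_w(x)|\lesssim_A R^{-d/4}\big(1+R^{-1/2}|x-y-2t\xi|\big)^{-A}.\tag{6}$$
The *tube* of $w$ is $\{0\le t\le R,\ |x-y-2t\xi|\le R^{1/2+\delta}\}$. For these wave packets, [GIOW, Theorem 4.2] reads as follows.

**Refined decoupling.** *Let $\kappa>0$, and let $\delta>0$ be sufficiently small. Let $W$ be a set of indices whose tubes meet a given $R$-cube, and suppose $h\le|c_w|\le2h$ for $w\in W$. Let $Y$ be a union of $R^{1/2}$-cubes in that cube, each meeting at most $\nu$ of these tubes. Then*
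$$\int_Y\Big|\sum_{w\in W}c_we^{it\Delta}\phi_w\Big|^p\lesssim_{\kappa,\delta}R^\kappa(\nu h^2)^{2/d}\sum_{w\in W}|c_w|^2 .$$

**Lemma 1.** *There is $D=D(N)$, with $D\to\infty$ and $D=N^{o(1)}$, such that the following holds. If $f\in\mathcal H_{2N}$, $0<r\le1$, and $E$ is a measurable subset of an interval of length $r^2$, then*
$$\|Uf\|_E\le D\,\|f\|^{1-2\theta}\sup_{t\in E}m_f(t,r)^\theta\qquad\text{and}\qquad\|Uf\|_E\le D\|f\|.$$

*Proof.* We first work on $\mathbb R^d$. Let $\hat g$ be supported in the unit ball, let $\emptyset\ne E\subset[0,R]$, and put
$$\mu=\sup_{t\in E,\,x}\int_{B(x,R^{1/2})}|e^{it\Delta}g|^2.$$
We claim that, for every $\kappa>0$,
$$\int_E\int_{\mathbb R^d}|e^{it\Delta}g|^p\lesssim_\kappa R^\kappa\mu^{2/d}\|g\|^2.\tag{7}$$

Write $g=\sum c_w\phi_w$ with $c_w=\langle g,\phi_w\rangle$. Consider an $R^{1/2}$-cube containing a point $(t,x)$ with $t\in E$, and let $W'$ index the $O(R^d)$ tubes meeting it. In $c_w=\langle e^{it\Delta}g,e^{it\Delta}\phi_w\rangle$, split $e^{it\Delta}g$ into its parts inside and outside $B(x,CR^{1/2+\delta})$.

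The inner part has squared norm $O(R^{d\delta}\mu)$, and we apply Bessel's inequality to it. The outer part contributes $O(R^{-d}\mu^{1/2})$ to each $c_w$ with $w\in W'$, by (6) and summation over $R^{1/2}$-balls. Hence
$$\sum_{w\in W'}|c_w|^2\lesssim R^{d\delta}\mu.\tag{8}$$
Every tube meets such a cube, so also $\sum_w|c_w|^p\lesssim R^{2\delta}\mu^{2/d}\|g\|^2$.

Tile $[0,R]\times\mathbb R^d$ by $R$-cubes $B$, and let $W_B$ index the tubes meeting $B$. Then $\#W_B\lesssim R^d$, and each $w$ lies in $O(1)$ of the sets $W_B$. On each $B$ we divide the packets into three groups.

* The packets with $w\notin W_B$ contribute $O(\sum_w|c_w|^p)$ to the integral, summed over all $B$, by (6) and Hölder's inequality.
* The packets in $W_B$ with $|c_w|\le R^{-d}\max_{W_B}|c_{w'}|$ satisfy the same bound, by the triangle inequality.
* The others form $O(\log 2R)$ dyadic classes $|c_w|\sim h$. Apply refined decoupling to each class, with $Y$ the union of the $R^{1/2}$-cubes of $B$ that meet $\{t\in E\}$. By (8) we may take $\nu h^2\lesssim R^{d\delta}\mu$.

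Summing, and taking $\delta$ small, proves (7).

Now let $f\in\mathcal H_{2N}$. We may assume $E\subset[0,r^2]$. Regard $f$ as a periodic function and put $g_\ell(x)=\chi(x/\ell)f(x)$ for $\ell\ge1$. Apply (7) to $g_\ell$ after parabolic rescaling by $N'=\max(3N,1/r)$. Here $R=(N'r)^2\le9N^2$.

Since $f$ is a trigonometric polynomial, for $|t|\le1$ we have
$$e^{it\Delta}g_\ell(x)=\chi(x/\ell)\,U(t)f(x)+O_f\big(\ell^{-1}(1+|x|/\ell)^{-d-1}\big).$$
So its mass in any $r$-ball is $O(m_f(t,r))+o(1)$ as $\ell\to\infty$. Divide the resulting inequality by $\ell^d/v$ and let $\ell\to\infty$. We obtain
$$\|Uf\|_E^p\lesssim_\kappa N^{2\kappa}\sup_{t\in E}m_f(t,r)^{2/d}\,\|f\|^2 .$$
Since $\kappa$ is arbitrary and $m_f\lesssim\|f\|^2$, the lemma follows. ∎

## 4. Concentration and spectral gaps

We say that a set $\Omega\subset\Gamma$ *omits* $(\alpha,\beta)$ if no $k,k'\in\Omega$ satisfy $\alpha<|k-k'|<\beta$. This property passes to subsets.

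**Lemma 2.** *Let $\|f\|\le1$, $0<\rho\le1/4$, $0<s_0\le s_1\le\rho^2$ and $0<\mu\le1$. There are $O(\mu^{-4})$ disjoint sets $\Omega_i$, each omitting $(\rho/s_0,\,1/(4s_1))$, such that $f_0=f-\sum_iP_{\Omega_i}f$ has the following property. For every interval $J$ of length $s_1$, the set*
$$\{t\in J:m_{f_0}(t,\rho)\ge\mu\}$$
*is covered by $O(\mu^{-2})$ intervals of length $s_0$.*

*Proof.* Let $n=\lceil C_0\mu^{-2}\rceil$, with $C_0=C_0(d)$ large. Suppose that $\|g\|\le1$ and that there are times $t_1,\dots,t_n$ with
$$m_g(t_i,\rho)\ge\mu,\qquad s_0\le|t_i-t_j|\le s_1\quad(i\ne j).$$
We claim that $\|P_\Omega g\|^2\gtrsim\mu^4$ for some $\Omega$ omitting $(\rho/s_0,1/(4s_1))$.

The claim implies the lemma. Start with $g=f$, and replace $g$ by $g-P_\Omega g$ as long as such times exist. We may take $\Omega$ inside the spectrum of $g$. By orthogonality, the process stops after $O(\mu^{-4})$ steps. For the final remainder $f_0$, a maximal $s_0$-separated subset of the set in the statement has fewer than $n$ points.

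To prove the claim, choose $y_i$ so that the self-adjoint operators $\Pi_i=U(-t_i)\chi_{y_i,\rho}U(t_i)$ satisfy $\langle\Pi_ig,g\rangle\ge\mu$. Their norms are $O(1)$, so
$$n^2\mu^2\le\Big\|\sum_i\Pi_ig\Big\|^2\le Cn+n^2\max_{i\ne j}\|\Pi_j\Pi_ig\|.$$
Thus for some $i\neq j$, with $s=t_j-t_i$,
$$\|\chi_{y_j,\rho}U(s)\chi_{y_i,\rho}\,U(t_i)g\|\ge\mu^2/2.\tag{9}$$

Expanding both cutoffs by (4), we find for $k,\ell\in\Gamma$ that
$$\big|\langle\chi_{y_j,\rho}U(s)\chi_{y_i,\rho}e_k,e_{k+\ell}\rangle\big|=\Big(\frac{\rho^d}{v}\Big)^2\Big|\sum_{\xi\in\Gamma}F(\rho\xi)\,e^{i\xi\cdot(y_j-y_i-2sk)}\Big|,$$
where
$$F(\zeta)=\hat\chi(\rho\ell-\zeta)\,\hat\chi(\zeta)\,e^{-is|\zeta|^2/\rho^2}.$$
The function $F$ is supported in the unit ball and vanishes unless $|\ell|\le2/\rho$. Its derivatives are uniformly bounded because $|s|\le\rho^2$. By (4) again, the matrix entry is
$$\lesssim\frac{\rho^d}{v}\,\mathbf 1_{|\ell|\le2/\rho}\,\big(1+|y_j-y_i-2sk|_M/\rho\big)^{-d}.$$
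There are $O(v\rho^{-d})$ such $\ell$. Young's inequality and (9) therefore give
$$\mu^4\lesssim\sum_k\big(1+|y_j-y_i-2sk|_M/\rho\big)^{-2d}|\hat g(k)|^2 .$$

Let $Z$ be a maximal $\rho$-separated subset of $M$. The sets $\Omega_z=\{k\in\Gamma:|2sk-z|_M\le\rho\}$, for $z\in Z$, cover $\Gamma$. By (5), the last sum is $\lesssim\max_z\|P_{\Omega_z}g\|^2$.

Finally, if $k,k'\in\Omega_z$, then $2s(k-k')$ is within $2\rho$ of $\Lambda$. So either $|2s(k-k')|\le2\rho$ or $|2s(k-k')|\ge1-2\rho\ge1/2$. Hence $\Omega_z$ omits $(\rho/s_0,1/(4s_1))$. ∎

Call $f$ *$(L,\eta)$-diffuse* if $f\in\mathcal H_N$, $\|f\|\le1$, and $\|P_\Omega f\|\le N^{-\eta}$ whenever $\operatorname{diam}\Omega\le L$. The next lemma contains the gap-enlarging argument.

**Lemma 3.** *For $\varepsilon,\eta>0$ there is $\sigma=\sigma(d,\varepsilon,\eta)>0$ such that the following holds for large $N$. Let $I$ be an interval of length $\rho^2\le N^{-\varepsilon}$, and let $f$ be $(1/\rho,\eta)$-diffuse. If $\Omega$ omits $(\rho^{-1},\rho^{-3/2})$, then $\|UP_\Omega f\|_I\le N^{-\sigma}$.*

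*Proof.* For $b\ge\rho^{-3/2}$ put
$$G(b)=\sup\{\|UP_\Omega f\|_I:\ \Omega\text{ omits }(1/\rho,b)\}.$$
We first show that
$$G(b)\lesssim D\mu^\theta+\mu^{-4}G(\rho^{-1/4}b)\qquad\text{for }\rho^{1/8}\le\mu\le1.\tag{10}$$

Let $\Omega$ omit $(1/\rho,b)$. Apply Lemma 2 to $g=P_\Omega f$ with
$$s_0=2\rho/b,\qquad s_1=\rho^{1/2}/b .$$
For large $N$ we have $s_0\le s_1\le\rho^2$. The spectrum of each extracted piece omits both $(1/\rho,b)$ and $(b/2,\rho^{-1/2}b/4)$. It therefore omits $(1/\rho,\rho^{-1/4}b)$. These pieces account for the second term of (10).

Let $g_0$ be the remainder, and let $E=\{t\in I:m_{g_0}(t,\rho)\ge\mu\}$. Lemma 1 gives $\|Ug_0\|_{I\setminus E}\le D\mu^\theta$.

The set $E$ is covered by $O(\mu^{-2}\rho^2/s_1)$ intervals of length $s_0$. Put $r=s_0^{1/2}$ and note that $1/r<b$. The spectrum of $\chi_{y,r}$ lies in $B(0,1/r)$, and that of $g_0$ omits $(1/\rho,b)$. Hence, for every $t$,
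$$m_{g_0}(t,r)\lesssim\frac{r^d}{v}\sum_{|k-k'|\le1/\rho}|\hat g_0(k)||\hat g_0(k')|\lesssim(r/\rho)^d .$$
Applying Lemma 1 at scale $r$ on each covering interval gives
$$\|Ug_0\|_E^p\lesssim\frac{\mu^{-2}\rho^2}{s_1}\cdot D^p\frac{s_0}{\rho^2}=2D^p\mu^{-2}\rho^{1/2}\le2D^p\mu^2\le 2(D\mu^\theta)^p.$$
This proves (10).

If $b>2N$ and $\Omega$ omits $(1/\rho,b)$, then the spectrum of $P_\Omega f$ has diameter at most $1/\rho$. In that case
$$G(b)\le DN^{-\eta}\le N^{-\sigma_0},\qquad\sigma_0=\min(\eta,\varepsilon)/2.$$

Now suppose that $G(\rho^{-1/4}b)\le N^{-\sigma'}$ with $0<\sigma'\le\sigma_0$. Then $\mu=N^{-\sigma'/8}\ge\rho^{1/8}$ is allowed in (10), and gives $G(b)\le N^{-\theta\sigma'/16}$ for large $N$.

Put $j=\lceil8/\varepsilon\rceil$, so that $\rho^{-3/2-j/4}>2N$. After $j$ steps we obtain $G(\rho^{-3/2})\le N^{-\sigma}$ with $\sigma=(\theta/16)^j\sigma_0$. ∎

**Proposition 4.** *For $\varepsilon,\eta>0$ there is $C=C(d,\varepsilon,\eta)$ such that the following holds for large $N$. Let $I$ be an interval with $|I|\le N^{-\varepsilon}$, let $1\le L\le N$, and let $f$ be $(L,\eta)$-diffuse. Then there is a union $X$ of at most $D^C$ intervals of length $L^{-2}$ with*
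$$\|Uf\|_{I\setminus X}\le C/D .$$

*Proof.* Take $\sigma$ from Lemma 3 and put $\gamma=\sigma/(d+5)$.

*One step.* Let $J$ be an interval of length $\rho^2\in(L^{-2},N^{-\varepsilon}]$, and let $N^{-\gamma}\le\mu\le1$. Note that $f$ is $(1/\rho,\eta)$-diffuse. Apply Lemma 2 to $f$ with $s_0=N^{-\gamma}\rho^2$ and $s_1=\rho^2$. The resulting sets $\Omega_i$ omit $(N^\gamma/\rho,1/(4\rho^2))$.

Tile $\mathbb R^d$ by cubes of diameter $1/\rho$. Colour them with $O(N^{d\gamma})$ colours, so that distinct cubes of the same colour are more than $N^\gamma/\rho$ apart. Two points of $\Omega_i$ of the same colour are then either within $1/\rho$, or at least $1/(4\rho^2)\ge\rho^{-3/2}$ apart. Lemma 3 applies to each colour class of each $\Omega_i$, so
$$\|U(f-f_0)\|_J\lesssim\mu^{-4}N^{d\gamma-\sigma}\le N^{-\gamma}\le\mu .$$
Applying Lemma 1 to $f_0$, we obtain a union $X_J$ of at most $C_1\mu^{-2}$ intervals of length $N^{-\gamma}|J|$ such that
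$$\|Uf\|_{J\setminus X_J}\lesssim D\mu^\theta.\tag{11}$$

*Iteration.* Define
$$n_0=1,\qquad \mu_j=(n_jD^2)^{-1/\theta},\qquad n_{j+1}=C_1n_j\mu_j^{-2}.$$
For $j\le\lceil2/\gamma\rceil$, both $n_j$ and $1/\mu_j$ are bounded by a fixed power of $D=N^{o(1)}$. Thus $\mu_j\ge N^{-\gamma}$ for large $N$.

Let $X_0=I$. Suppose that $X_j$ is a union of at most $n_j$ intervals of length $N^{-j\gamma}|I|>L^{-2}$. Apply (11) with $\mu=\mu_j$ to each of them, and let $X_{j+1}$ be the union of the sets $X_J$. Then
$$\|Uf\|_{X_j\setminus X_{j+1}}\lesssim n_jD\mu_j^\theta=1/D.$$
After at most $\lceil2/\gamma\rceil$ steps the intervals have length at most $L^{-2}$. Enlarge them to length $L^{-2}$ and add the errors. ∎

## 5. Data with few small frequency cubes

In this section $I=[0,T]$ with $T\le1$. The first lemma is the flat case of [BGT], with the constant tracked.

**Lemma 5.** *If the spectrum of $f$ has diameter at most $V$, where $V\ge1$, then $\|Uf\|_I\le(S_d+CTV)\|f\|$.*

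*Proof.* By (2) we may assume $f\in\mathcal H_V$. Fix $\beta\in C_c^\infty(B(0,1/2))$ with $\|\beta\|=1$. Let $u=Uf$ and $w_y=\beta(\cdot-y)u$. We may view $w_y$ as a function on either $M$ or $\mathbb R^d$. It solves
$$(i\partial_t+\Delta)w_y=F_y:=2\nabla\beta(\cdot-y)\cdot\nabla u+\Delta\beta(\cdot-y)\,u.$$
Duhamel's formula on $\mathbb R^d$ gives
$$\|w_y\|_I\le S_d\Big(\|w_y(0)\|+\int_I\|F_y(t)\|\,dt\Big).$$
Since $|u|^2=\int_M|w_y|^2dy$, Minkowski's inequality gives $\|u\|_I^2\le\int_M\|w_y\|_I^2\,dy$. It remains to note that $\int_M\|w_y(0)\|^2dy=\|f\|^2$ and $\int_M\|F_y(t)\|^2dy\lesssim V^2\|f\|^2$. ∎

From now on, $a=\theta/32$.

**Lemma 6.** *Suppose that the spectrum of $f$ lies in at most $T^{-a}$ disjoint cubes of side $L$, where $1\le L\le T^{-1/2-a}$. Then $\|Uf\|_I\le(S_d+CT^a)\|f\|$.*

*Proof.* Normalize $\|f\|=1$. Put $V=T^{-3/4}$ and $u_Q=UP_Qf$. Join two of the cubes if their distance is at most $V$. The connected components $\Omega_\alpha$ have diameter $O(T^{-a}V)$. Comparing each term $UP_{\Omega_\alpha}f$ with the largest one gives, pointwise,
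$$|Uf|\le\max_\alpha|UP_{\Omega_\alpha}f|+\sum_{\operatorname{dist}(Q,Q')>V}|u_Qu_{Q'}|^{1/2}.\tag{12}$$
By Lemma 5 and the inequality $\sum_\alpha\|P_{\Omega_\alpha}f\|^p\le1$, the first term has $L^p$ norm at most $S_d+CT^{1/4-a}$.

For the other terms we use the standard inequality
$$\int_I\Big|\sum_kc_ke^{-it\omega_k}\Big|^2dt\lesssim T\,\max_{k'}\#\{k:|\omega_k-\omega_{k'}|\le1/T\}\sum_k|c_k|^2 .$$
It follows from Schur's test after majorizing $\mathbf 1_I$ by a function with Fourier support in $[-1/T,1/T]$.

The coefficient of $e_\ell$ in $u_Qu_{Q'}$ is
$$v^{-1/2}\sum_{k\in Q\cap(\ell-Q')}\hat f(k)\hat f(\ell-k)e^{-it\omega_k},\qquad\omega_k=\tfrac12|\ell|^2+2|k-\ell/2|^2.$$
Here $|k-\ell/2|\ge V/2$. So the condition $|\omega_k-\omega_{k'}|\le1/T$ confines $k$ to a spherical shell of thickness $O(1/(TV))$, and $1/(TV)\ge1$. A sphere meets a cube of side $O(L)$ in area $O(L^{d-1})$. By (3), the number of such $k$ is $O(vL^{d-1}/(TV))$. Hence
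$$\|u_Qu_{Q'}\|_{L^2(I\times M)}^2\lesssim L^{d-1}/V.$$

We also have $\|u_Qu_{Q'}\|_{L^1(I\times M)}\le T$ and $\|u_Qu_{Q'}\|_\infty\lesssim L^d$. Since $p/2=1+2/d$, Hölder's inequality gives
$$\int_{I\times M}|u_Qu_{Q'}|^{p/2}\lesssim L\,T^{1-\frac1d}\Big(\frac{L^{d-1}}{V}\Big)^{\frac1d}=(TL^2)^{1-\frac1d}\Big(\frac LV\Big)^{\frac1d}\le T^{\frac1{4d}-2a}.$$
So each summand in (12) has $L^p$ norm $O(T^{\theta/8-a})=O(T^{3a})$. There are at most $T^{-2a}$ summands. ∎

## 6. Separated time intervals are almost orthogonal

We need a dispersive estimate that does not depend on the frequency.

**Lemma 7.** *Let $0<r\le1$, $t\neq0$ and $\omega=r^2/|t|+|t|$. For all $y,y'\in M$,*
$$\|\chi_{y',r}U(t)\chi_{y,r}\|_{L^2\to L^2}\lesssim\omega^{1/3}.$$

*Proof.* We may assume that $y=0$ and that $\omega$ is small. Note that $r\le\omega$. Choose $\xi\in\Gamma$ with $r/|t|\le|\xi|\le r/|t|+2\pi d$. Then $r|\xi|\lesssim\omega$ and $r\le|t\xi|\lesssim\omega$.

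Let $n=\lceil\omega^{-2/3}\rceil$. The points $2jt\xi$, for $1\le j\le n$, lie in $B(0,1/4)$. They are therefore $r$-separated in $M$.

Let $h=\chi_{0,r}g$ with $\|g\|=1$. Since $|e^{ij\xi\cdot x}-1|\le n|\xi||x|_M$, estimate (4) gives
$$\|e^{ij\xi\cdot x}h-h\|\lesssim nr|\xi|\lesssim\omega^{1/3}.$$
By (2), for every $j\le n$,
$$\|\chi_{y',r}U(t)h\|\le\|\chi_{y'-2jt\xi,r}U(t)h\|+C\omega^{1/3}.$$
By (5), $\sum_j\chi_{y'-2jt\xi,r}^2\lesssim1$. So for some $j$ the first term on the right is $O(n^{-1/2})=O(\omega^{1/3})$. ∎

**Lemma 8.** *Let $r^2\le s\le\tau\le1$. Let $X$ be a union of $K$ disjoint intervals of length $r^2$, all contained in an interval of length $\tau$. Then for $f\in\mathcal H_N$,*
$$\|Uf\|_X^2\le\Big(\mathbf C(2N,2Ks)^2+CK^2D^2\,(r^2/s+\tau)^{\theta^2/3}\Big)\|f\|^2 .$$

*Proof.* Fix $\psi\in C_c^\infty(B(0,2))$ with $0\le\psi\le1$ and $\psi=1$ on the unit ball. Let $\Psi$ be the multiplier $\psi(k/N)$. Let $A_E:L^2(M)\to L^p(E\times M)$ be the operator $g\mapsto U\Psi g$. It suffices to bound $\|A_X\|^2=\|A_XA_X^*\|_{p'\to p}$.

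The operator $\Psi$ is an integral of translations against a kernel with $L^1$ norm $O(1)$. Hence
$$m_{\Psi g}(t,r)\lesssim\|g\|\sup_y\|\chi_{y,r}U(t)g\|.$$
For an interval $J$ of length $r^2$, Lemma 1 then gives $\|A_J\|\le D$ and
$$\|A_Jg\|_p\lesssim D\|g\|^{1-\theta}\sup_{t\in J,\,y}\|\chi_{y,r}U(t)g\|^\theta.\tag{13}$$

Let $J,J'$ be two of the given intervals at distance greater than $s$, and put $\omega=r^2/s+\tau$. For $t\in J$, Lemma 7 and (13) on $J'$ give
$$\|A_{J'}U(-t)\chi_{y,r}\|_{2\to p}\lesssim D\omega^{\theta/3}.$$
By duality, $\|\chi_{y,r}U(t)A_{J'}^*\|_{p'\to2}\lesssim D\omega^{\theta/3}$. Applying (13) on $J$ to $g=A_{J'}^*F$ now yields
$$\|A_JA_{J'}^*\|_{p'\to p}\lesssim D^2\omega^{\theta^2/3}.\tag{14}$$

Join two of the intervals if their distance is at most $s$. Each connected component $X_\alpha$ lies in an interval of length $2Ks$, so $\|A_{X_\alpha}\|\le\mathbf C(2N,2Ks)$. Since $p'\le p$, the block-diagonal part of $A_XA_X^*$ has norm at most $\max_\alpha\|A_{X_\alpha}\|^2$. The rest is a sum of at most $K^2$ operators satisfying (14). ∎

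## 7. Proof of the theorem

### The upper bound

Put $c(\varepsilon)=\limsup_{N\to\infty}\mathbf C(N,N^{-\varepsilon})$. By Lemma 5, $c(\varepsilon)\le S_d$ for $\varepsilon>1$. It therefore suffices to prove, for $0<\varepsilon\le1$ and $\varepsilon'=(1+a/4)\varepsilon$, that
$$c(\varepsilon')\le S_d\quad\Longrightarrow\quad c(\varepsilon)\le S_d.\tag{15}$$

Assume $c(\varepsilon')\le S_d$. Fix an integer $n\ge1$ and put
$$T=N^{-\varepsilon},\qquad I=[0,T],\qquad\eta=\frac{\varepsilon a}{10n}.$$
All $o(1)$ terms below refer to $N\to\infty$ with $n$ and $\varepsilon$ fixed. Let $f\in\mathcal H_N$ with $\|f\|=1$.

**Step 1: decomposition.** For $0\le j\le n$, let $L_j$ be the largest power of $2$ not exceeding $T^{-(1+a+ja/n)/2}$. Then
$$L_j\le T^{-1/2-a}\le N,\qquad L_j^{-2}\lesssim T^{1+a},\qquad L_j^2/L_{j+1}^2\lesssim N^{-10\eta}.$$

Let $\Omega_j$ be the union of the half-open dyadic cubes $Q$ of side $L_j$ with $\|P_Qf\|>N^{-2\eta}$. There are at most $N^{4\eta}\le T^{-a}$ such cubes, and $\Omega_j\subset\Omega_{j+1}$. By pigeonholing, there is $j<n$ with $\|P_{\Omega_{j+1}\setminus\Omega_j}f\|^2\le1/n$. Write $f=g_1+g_2+g_3$, where
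$$g_1=P_{\Omega_j}f,\qquad g_2=P_{\Omega_{j+1}\setminus\Omega_j}f,\qquad g_3=f-P_{\Omega_{j+1}}f .$$
Lemma 6 gives
$$\|Ug_1\|_I\le S_d\|g_1\|+o(1),\qquad\|Ug_2\|_I\le S_d\,n^{-1/2}+o(1).\tag{16}$$

**Step 2: $Ug_3$ is small outside a few short intervals.** A set of diameter $L_{j+1}$ meets at most $3^d$ dyadic cubes of that side. So $g_3$ is $(L_{j+1},\eta)$-diffuse for large $N$. Put $r=1/L_{j+1}$. Proposition 4 gives a union $X$ of $K\le N^{o(1)}$ intervals of length $r^2$ with
$$\|Ug_3\|_{I\setminus X}=o(1).\tag{17}$$
After at most doubling $K$, we may take these intervals from a grid, so that they are disjoint. We discard those that miss $I$.

**Step 3: $Ug_1$ is small on $X$.** By conservation of mass and the $L^\infty$ bound following (3),
$$\|Ug_1\|_X^p\le|X|\,\|Ug_1\|_\infty^{4/d}\lesssim KL_{j+1}^{-2}\,(N^{4\eta}L_j^d)^{2/d}\lesssim KN^{-2\eta}=o(1).\tag{18}$$

**Step 4: $Ug_3$ on $X$.** Apply Lemma 8 with $s=T^{1+a/2}$ and $\tau=3T$. Since $r^2/s+\tau\lesssim T^{a/2}$ and $KD\le N^{o(1)}$, the error term there is $o(1)$. Also $2Ks\le(2N)^{-\varepsilon'}$ for large $N$. The hypothesis $c(\varepsilon')\le S_d$ therefore gives
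$$\|Ug_3\|_X\le S_d\|g_3\|+o(1).\tag{19}$$

**Step 5: conclusion.** Split $I$ into $I\setminus X$ and $I\cap X$. By (16)–(19),
$$\|U(g_1+g_3)\|_I^p\le S_d^p\big(\|g_1\|^p+\|g_3\|^p\big)+o(1)\le S_d^p+o(1),$$
because $\|g_1\|^2+\|g_3\|^2\le1$ and $p>2$. Adding $Ug_2$ and taking the supremum over $f$ and $M$ gives
$$c(\varepsilon)\le S_d(1+n^{-1/2}).$$
Letting $n\to\infty$ proves (15). Hence $c(\varepsilon)\le S_d$ for every $\varepsilon>0$.

This proves (1) for large $N$. For bounded $N$, it follows from $\|Uf\|_\infty\lesssim N^{d/2}\|f\|$ and conservation of mass.

### The lower bound

Let $0<\varepsilon<2$. Take $g$ with $\hat g\in C_c^\infty(B(0,R))$ for some $R$. Put $L=N/R$ and
$$f(x)=\sum_{\lambda\in\Lambda}L^{d/2}g(L(x-\lambda))\in\mathcal H_N.$$
Fix $\tau>0$. The functions $e^{it\Delta}g$ with $|t|\le\tau$ are uniformly Schwartz. Hence, as $N\to\infty$,
$$\|f\|\to\|g\|,\qquad\|Uf\|_{[-\tau L^{-2},\,\tau L^{-2}]}\to\|e^{it\Delta}g\|_{L^p([-\tau,\tau]\times\mathbb R^d)}.$$
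For large $N$ this interval is shorter than $N^{-\varepsilon}$. Translate in time, let $\tau\to\infty$, and use the density of such $g$ in $L^2(\mathbb R^d)$. This gives $\liminf_{N\to\infty} C_M(N,N^{-\varepsilon})\ge S_d$. ∎

## References

[Ba] W. Banaszczyk, *New bounds in some transference theorems in the geometry of numbers*, Math. Ann. 296 (1993).

[Bo] J. Bourgain, *Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations, I*, Geom. Funct. Anal. 3 (1993).

[BD] J. Bourgain and C. Demeter, *The proof of the $\ell^2$ decoupling conjecture*, Ann. of Math. 182 (2015).

[BGT] N. Burq, P. Gérard and N. Tzvetkov, *Strichartz inequalities and the nonlinear Schrödinger equation on compact manifolds*, Amer. J. Math. 126 (2004).

[DFGGL] Y. Deng, C. Fan, S. Guo, Z. Guo and Y. Luo, *Sharp Strichartz estimates on the one-dimensional torus*, arXiv:2609.18670.

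[GIOW] L. Guth, A. Iosevich, Y. Ou and H. Wang, *On Falconer's distance set problem in the plane*, Invent. Math. 219 (2020).

[HK1] S. Herr and B. Kwak, *Strichartz estimates and global well-posedness of the cubic NLS on $\mathbb T^2$*, Forum Math. Pi 12 (2024).

[HK2] S. Herr and B. Kwak, *Global well-posedness of the cubic nonlinear Schrödinger equation on $\mathbb T^2$*, arXiv:2502.17073.

[LSW] R. Liang, S. Shen and Y. Wang, *Sharp Strichartz estimates on quadratic irrational tori*, arXiv:2609.21069.

[LY] Z. K. Li and P.-L. Yung, *An improved high-low method for the parabola*, arXiv:2609.33949.

[Q] C. Quinn, *Lossless Strichartz estimates on rectangular tori over short time intervals*, arXiv:2601.09895.

[SY] N. Skouloudis and J. Yu, *Strichartz estimates and small-mass global well-posedness for the periodic quintic NLS in 1D*, arXiv:2606.00389.

[WX] M. Wang and Y. Xiong, *Strichartz estimates on two-dimensional irrational tori*, arXiv:2610.09689.
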